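# Sampling and counting regular hypergraphs through the margins of contingency tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uniform random hypergraphs with prescribed degrees are a basic null model for contacts that occur in groups. The published polynomial-time samplers for simple regular hypergraphs need the number of edges to be at most about the square root of the number of possible edges. We remove this restriction. The switch chain on simple $d$-regular $k$-uniform hypergraphs with $n$ vertices is irreducible and mixes in $O((nd)^3\log n)$ steps for all feasible $n$, $k$ and $d$, with an absolute implied constant. We also give a fully polynomial randomized approximation scheme for their number. Both results extend to stratified populations whose strata are not very small, and hence to multiway binary tables with uniform margins. The proof uses an analogue of reciprocity: the updates of two disjoint pairs of vertices condition on the two margins of the same contingency tables.

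## 1. Introduction

This article shows that the switch Markov chain samples simple regular hypergraphs in polynomial time, whatever the number of vertices $n$, the edge size $k$ and the degree $d$. A hypergraph records contacts that take place in groups, and it is *simple* if no group is repeated. Comparing an observed contact pattern with chance requires sampling such hypergraphs with the degrees held fixed. Some condition on the degrees is unavoidable, because it is NP-complete to decide whether a general sequence is realized by a simple 3-uniform hypergraph (Deza et al., 2018). Regular sequences are therefore the central case.

Our approach has a parallel in the analysis of contact surveys. Dan et al. (2026) consider data in which a feature of the contacted individual is hidden. Because each contact can be reported from either side, two such partial views are the two margins of one contingency table, whose cells obey the Fréchet bounds (Dobra and Fienberg, 2000). A similar structure arises in a Markov chain. Resampling the groups of two individuals amounts to hiding which of the two attends each group. For two disjoint pairs, the resulting partial views are the row and column margins of a family of $2\times2$ tables. There can be exponentially many tables, but the interaction between the two updates is carried almost entirely by low-degree polynomials of the margins.

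Earlier work on the switch chain has concentrated on graphs. Kannan, Tetali and Vempala (1999) treated regular bipartite graphs, and Cooper, Dyer and Greenhill (2007) treated regular graphs of every degree. For simple hypergraphs, Dyer et al. (2021) sample a bipartite incidence graph and reject it if an edge is repeated. With $M=nd/k$ edges, their guarantee requires $\binom M2\le c\binom nk$ for a constant $c<1$. For fixed $k$ this means $d=O(n^{k/2-1})$, whereas $d$ can be of order $n^{k-1}$. Chodrow (2020) proposed a chain that acts directly on hypergraphs, allowing repeated edges, and Greenhill (2021, Section 6.4.5) lists its mixing time as an open problem.

More recently, Fu, Qin and Wang (2026) proved rapid mixing for all bipartite degree sequences, and OpenAI (2026) did so for all simple graphs. We take from Fu, Qin and Wang the comparison with pair resampling and the expansion of the squared generator over triples, which goes back to Caputo (2008). In their setting, updates of disjoint pairs commute. For graphs, two disjoint pairs share a single table. Our contribution is to control an unbounded number of shared tables, and to strengthen the three-row inequality enough to pay for them.

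Section 2 sets up the model and builds to the mixing bound, Proposition 6. Section 3 treats counting, Section 4 specializes to regular hypergraphs and multiway tables, and Section 5 discusses limitations. The propositions are proved in Section A.

## 2. Methodology

### 2.1 Notation, Definitions, and Connectivity

Let $V$ be a population of $n\ge2$ individuals, partitioned into strata $V_1,\dots,V_K$. A *group* is a nonempty set $e\subseteq V$, and its *composition* is $(|e\cap V_a|)_{a\le K}$. A *hypergraph* $G$ is a set of distinct groups, and the degree $d(v)$ is the number of its groups that contain $v$. We write $e+v$ and $e-v$ for adding and removing an individual.

Fix a count $Z_c$ for each composition $c$, and let $\mathcal X$ be the set of hypergraphs with these counts. The number of groups, the number of incidences and the mean degree in stratum $a$ are
$$M=\sum_cZ_c,\qquad D=\sum_{c,a}c_aZ_c,\qquad d_a=\frac1{|V_a|}\sum_cc_aZ_c .$$
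We assume that $M\ge1$, that $\mathcal X\neq\emptyset$, and that each $d_a$ is an integer. The target is the uniform distribution on
$$\Omega=\{G\in\mathcal X:\ d(v)=d_a\text{ for all }a\text{ and all }v\in V_a\}.$$
With one stratum and one group size, $\Omega$ is the set of simple regular uniform hypergraphs.

The *switch chain* stays put with probability $1/2$. Otherwise it draws two incidences $u\in e$ and $v\in e'$, independently and uniformly. It replaces $e,e'$ by $e-u+v$ and $e'-v+u$ if $u,v$ share a stratum, $v\notin e$, $u\notin e'$, and neither new group is already present. In all other cases it stays put. The transition matrix is symmetric.

**Proposition 1 (Connectivity).** *The set $\Omega$ is nonempty and is connected by switches.*

### 2.2 Resampling from Partial Views

Throughout, *pairs* and *triples* of individuals lie within a single stratum. Let $\Gamma=\prod_a\mathrm{Sym}(V_a)$. For a pair or triple $W$, two hypergraphs are *$W$-equivalent* if they contain equally many groups from each orbit of $\mathrm{Sym}(W)$. A *$W$-fiber* is the intersection of an equivalence class with $\Omega$. An orbit is *active* if the hypergraph contains some but not all of its members.

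For $p=\{u,v\}$, the active orbits have the form $\{S+u,S+v\}$. Let $\mathcal S_p$ be the family of these sets $S$, and put $N_p=|\mathcal S_p|$. Set $\sigma_S=1$ if $S+u\in G$, and $\sigma_S=-1$ otherwise. Since $d(u)-d(v)=\sum_S\sigma_S$, a $p$-fiber is the *balanced slice*
$$\Big\{\sigma\in\{\pm1\}^{\mathcal S_p}:\ \sum_S\sigma_S=0\Big\}.$$
A switch at $p$ exchanges two opposite signs.

For $T=\{u,v,w\}$, encode each orbit of size three as a binary column with rows indexed by $T$. For $\{S+u,S+v,S+w\}$, the entry in row $u$ indicates $S+u\in G$. For $\{S+v+w,S+u+w,S+u+v\}$, it indicates $S+v+w\notin G$. A $T$-equivalence class is then the set of three-row binary matrices with given column sums, and the row sums are the three degrees up to a common constant. If $m_T$ is the number of active orbits, then
$$N_p\le m_T\quad(p\subset T),\qquad \sum_{p\subset T}N_p=2m_T.\tag{2.1}$$

On $L^2(\Omega)$ with the uniform measure, let $E_p$ average over $p$-fibers. Put
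$$h_p=I-E_p,\qquad H=\sum_ph_p,\qquad H_T=\sum_{p\subset T}h_p.$$
For a function $f$, write $g_p=h_pf$. Then $\langle f,Hf\rangle=\sum_p\|g_p\|^2$ and
$$\|Hf\|^2=\sum_p\|g_p\|^2+\sum_T\langle f,(H_T^2-H_T)f\rangle+\sum_{p\cap q=\emptyset}\langle g_p,g_q\rangle,\tag{2.2}$$
where the last sum is over ordered $(p,q)$. That sum can be negative, so we need a surplus from the triples.

**Proposition 2 (Surplus from Equal Degrees).** *On a $T$-fiber, restrict $H_T$ to the mean-zero functions that are invariant under $\mathrm{Sym}(T)$. Its eigenvalues are at least $7/6$ if $m_T\ne4$, and at least $1$ if $m_T=4$.*

Fu, Qin and Wang prove the bound $1$ for arbitrary row sums. The extra $1/6$ accumulates over the triples containing a pair, so it grows with the size of the stratum.

### 2.3 Reciprocity Between Disjoint Pairs

Fix disjoint pairs $p=\{u,v\}$ and $q=\{x,y\}$. An orbit of size four under the group generated by $(uv)$ and $(xy)$ is a binary table
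$$\begin{pmatrix}\mathbf 1[R+u+x\in G]&\mathbf 1[R+u+y\in G]\\ \mathbf 1[R+v+x\in G]&\mathbf 1[R+v+y\in G]\end{pmatrix}.$$
The $p$-fiber records its column margins, and the $q$-fiber records its row margins. The Fréchet bounds, applied to the table and to its complement, determine every entry unless both margins equal $(1,1)$.

A *block* is the set of states in $\Omega$ with given totals in all orbits of this group. Within a block the variables are as follows.

- An active orbit of size two carries a *row sign* if $(uv)$ moves it, and a *column sign* otherwise.
- A table with total 1 or 3 carries one row sign and one column sign.
- A table with total 2 has a full row, has a full column, or is one of the two diagonals.

Let $N_1$ and $N_2$ count the row and column signs in the first two items. Let $L\le M$ count the tables with total 2. Among these, let $A$ be the set with a full row and $B$ the set with a full column. Each member of $A$ carries a row sign of weight two, and each member of $B$ a column sign of weight two.

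The only constraints are $d(u)=d(v)$ and $d(x)=d(y)$. They say that the weighted row signs sum to zero, and so do the weighted column signs. In particular $N_1$ and $N_2$ are even.

For independent fair signs and even $N$, define
$$\omega(N,a)=\mathbb P(\sigma_1+\dots+\sigma_N+2\varepsilon_1+\dots+2\varepsilon_a=0),\qquad \beta(N)=\omega(N,0).$$
Then $\omega(N,a)\le\beta(N)$. Within a block, for disjoint $A$ and $B$,
$$\mathbb P(A,B)\propto\omega(N_1,|A|)\,\omega(N_2,|B|),\qquad N_p=N_1+2(L-|B|),\qquad N_q=N_2+2(L-|A|).\tag{2.3}$$

An *atom* is the part of a block with given $(A,B)$. Let $\Pi$ average over atoms.

**Proposition 3 (Reduction to the Margins).** *The projection $\Pi$ commutes with $E_p$ and $E_q$, and*
$$\langle g_p,g_q\rangle\ge\langle\Pi g_p,\Pi g_q\rangle.$$
*On functions of $(A,B)$ in a block, $E_p=\mathbb E[\,\cdot\mid B]$ and $E_q=\mathbb E[\,\cdot\mid A]$.*

Any negative interaction therefore passes through two disjoint random sets. Conditioning one on the other has a strong smoothing effect.

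**Proposition 4 (Smoothing Across Margins).** *In a block with $L\ge1$:*

1. *The correlation between a function of $A$ and a function of $B$ is at most $1-1/(2L)$.*
2. *For every function $\psi(B)$ and integer $J\ge1$, some polynomial $\phi$ of degree at most $J$ in the indicators $\mathbf 1[i\in A]$ satisfies*
$$\|\mathbb E[\psi\mid A]-\phi\|^2\le(2L+1)^3\,2^{-J}\|\psi\|^2.$$

### 2.4 Extension to All Pairs

In a $p$-fiber, call $\{S,S'\}\subseteq\mathcal S_p$ a *$q$-couple* if $S\triangle S'=q$. The $q$-couples are disjoint and correspond to the tables with total 2 outside $B$. Such a table lies in $A$ exactly when $\sigma_S\sigma_{S'}=1$.

Let $\Lambda_{pq}$ act on each $p$-fiber as the orthogonal projection onto polynomials of degree at most $J$ in these products. A fiber may interact with order $n^2$ pairs $q$, but the corresponding subspaces overlap very little.

**Proposition 5 (Low-Degree Overlap).** *There is an absolute constant $C_1$ such that, whenever $E_pg=0$,*
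$$\sum_{q:\,q\cap p=\emptyset}\|\Lambda_{pq}g\|^2\le C_1\sqrt J\,\log(4J)\,\|g\|^2.$$

By Proposition 4 it is enough to take $J$ of order $\log(nM)$. This leads to the main result.

**Proposition 6 (Rapid Mixing).** *There is an absolute constant $C_0$ with the following property. Suppose that every stratum satisfies*
$$|V_a|=1\qquad\text{or}\qquad|V_a|\ge C_0\big(\log(nM)\big)^{2/3}.\tag{2.4}$$
*Then the switch chain on $\Omega$ has spectral gap at least $1/(50D^2)$. From any start, it is within $\epsilon$ of uniform in total variation after $\lceil50D^2(D\log n+\log\epsilon^{-1})\rceil$ steps.*

No assumption is made on the density or on the group sizes.

## 3. Approximate Counting

The usual reduction from counting to sampling conditions on individual edges, which destroys regularity. We instead add singleton strata that gradually relax the degree constraints.

**Proposition 7 (Approximate Counting).** *Under (2.4), a randomized algorithm estimates $|\Omega|$ within a factor $1\pm\epsilon$, with probability at least $3/4$, in time polynomial in $n$, $M$ and $1/\epsilon$.*

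## 4. Case Studies

### 4.1 Regular hypergraphs of every degree and edge size

With a single stratum we have $M\le2^n$, so $\log(nM)\le2n$ and (2.4) holds once $n\ge4C_0^3$. Only finitely many instances have smaller $n$, and each is connected by Proposition 1. Propositions 6 and 7 therefore give the following.

**Corollary.** *There is an absolute constant $C$ such that, for all feasible $n,k,d$, the switch chain on simple $d$-regular $k$-uniform hypergraphs with $n$ vertices has mixing time at most*
$$C(nd)^2\big(nd\log n+\log\epsilon^{-1}\big).$$
*The number of these hypergraphs has a randomized approximation scheme whose running time is polynomial in $n$, $d$ and $1/\epsilon$.*

The output has size $nd$, so the bound is polynomial even when $k$ is proportional to $n$. The same argument covers regular hypergraphs with a prescribed number of edges of each size.

### 4.2 Multiway binary tables with uniform margins

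Take $k$ strata of size $s$ and the single composition $(1,\dots,1)$. Then $\Omega$ consists of the binary $s\times\dots\times s$ arrays whose one-way margins all equal $d$. Since $nM\le ks^{k+1}$, condition (2.4) holds for all but finitely many $s$ when $k$ is fixed. In each fixed dimension, these tables can thus be sampled and approximately counted in polynomial time for every $s$ and $d$.

## 5. Discussion and Conclusion

We have shown that regularity alone makes simple hypergraphs easy to sample and to count. Equal degrees create a surplus in triples, and reciprocity confines the loss from disjoint pairs to low-degree functions of table margins.

The results have limitations. We do not expect the exponent in the mixing time to be optimal, and we have not optimized $C_0$. In stratified populations, connectivity holds for all stratum sizes, but our mixing proof needs (2.4). We also do not treat unequal degrees within a stratum. In view of the hardness of general sequences, it would be useful to know how much irregularity the chain tolerates.

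## A. Derivations and Proofs

| Notation | Description |
|---|---|
| $N_p$, $m_T$ | Numbers of active orbits for a pair and for a triple |
| $E_p$, $h_p$, $g_p$ | Average over $p$-fibers, $I-E_p$, and $h_pf$ |
| $N_1$, $N_2$, $L$ | Numbers of row signs and column signs of weight one, and of tables with total 2, in a block |
| $A$, $B$ | Tables with total 2 that have a full row, or a full column |
| $\Pi$ | Average over atoms |
| $\Lambda_{pq}$ | Projection onto polynomials of degree at most $J$ in the products over $q$-couples |

We use three classical results.

- **Ryser (1957).** Binary matrices with the same row and column sums are connected by $2\times2$ interchanges.
- **Newman (1942).** Suppose a reduction relation has no infinite chain, and any two one-step reductions of an element have a common further reduction. Then each element reduces to a unique irreducible element.
- **Diaconis and Shahshahani (1981).** In any orthogonal representation of $\mathrm{Sym}(r)$, the sum of $I-\tau$ over all transpositions $\tau$ is at least $r$ on the orthogonal complement of the invariant vectors.

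### A.1 Proof of Proposition 1

We work in $\mathcal X$. For a pair $p=\{u,v\}$, a *flip* $u\to v$ changes one sign $\sigma_S$ from $+1$ to $-1$. One exists whenever $d(u)>d(v)$. We need three facts.

(a) *If $W$ is a pair or triple, $W$-equivalent hypergraphs with the same degrees are connected by switches.* This is immediate for pairs, and for triples it is Ryser's theorem.

(b) *Let $q$ be disjoint from $p$, let $G,G'$ be $q$-equivalent, and suppose $d(u)>d(v)$. Then some flips $u\to v$ of $G$ and $G'$ give $q$-equivalent results.* Among the orbits of Section 2.3, choose one that contributes positively to $d(u)-d(v)$. If it has size two, $G$ and $G'$ agree on it and we flip there. If it is a table, they have the same row margins, and each has a column $(1,0)^\top$. Flipping such a column in each leaves the row margins equal.

(c) *If $G,G'$ differ by a switch and $d(u)>d(v)$, then the results of any flips $u\to v$ of $G$ and $G'$ are connected by switches.* Use (a) if the pair of the switch meets $p$, and use (a) and (b) otherwise.

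Let $\approx$ be the equivalence generated by switches and by the action of $\Gamma$. A *descent* is a flip $u\to v$ with $d(u)\ge d(v)+2$. Descents decrease $\sum_vd(v)^2$, so they define a reduction on $\approx$-classes with no infinite chain. Because each $d_a$ is an integer, a hypergraph has no descent exactly when it lies in $\Omega$. In particular $\Omega\neq\emptyset$.

By (c) and relabeling, two descents from one class can be taken to start at the same $G$. Let them be $u\to v$ and $x\to y$, with results $G_1$ and $G_2$.

- If the pairs coincide, then $G_1\approx G_2$ by (a).
- If their union is a triple $T$, continue both with descents inside $T$ until its degrees differ by at most one. After relabeling $T$, the results are $T$-equivalent and have the same degrees, so (a) applies.
- If the pairs are disjoint, apply (b) to $G$ and $G_2$. This gives flips $u\to v$ with $\{x,y\}$-equivalent results $G_1'$ and $G_3$. By (a), $G_1'\approx G_1$, and any flip $x\to y$ of $G_1'$ lies in the class of $G_3$.

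By Newman's lemma, each class has a unique terminal class. Now any flip $u\to v$ from $G$ to $G'$ is a descent, is the reverse of a descent, or has $d(u)=d(v)+1$. In the last case $G'\approx(uv)G$ by (a). So flips preserve the terminal class.

The groups of a given composition are connected by single replacements within strata. Any two placements of equally many identical tokens on distinct vertices of a connected graph are connected by moves to empty neighbors. Hence flips connect $\mathcal X$, and $\Omega$ is one $\approx$-class. Finally, within $\Omega$ each transposition in $\Gamma$ is realized by switches, by (a). ∎

### A.2 Proof of Proposition 2

Suppose the fiber has $s$ columns with sum one (*singles*) and $t$ columns with sum two (*doubles*), so that $m:=m_T=s+t$. Label a single by the row containing its 1, and a double by the row containing its 0. Let $R_i$ be the set of columns with label $i$. The row sums are equal exactly when each $R_i$ has $\delta=(s-t)/3$ more singles than doubles.

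We have $H_T=3I-\sum_i\mathbb E[\,\cdot\mid R_i]$. Define
$$\mathcal K\phi(R)=\mathbb E[\phi(R_1)\mid R_3=R].$$
Let $f$ be an invariant mean-zero eigenfunction of $H_T$ with eigenvalue $3-\mu$, where $\mu\ne0$, and write $\mathbb E[f\mid R_i]=\phi(R_i)$. Then $\mu f=\sum_i\phi(R_i)$, so $\phi\ne0$ and $\mu\phi=\phi+2\mathcal K\phi$. It therefore suffices to show that every eigenvalue $\kappa$ of $\mathcal K$ on mean-zero functions is at most $5/12$ if $m\ne4$, and at most $1/2$ if $m=4$.

Given $R_3$, suppose $r$ doubles and $r+2\delta$ singles remain, and put $N=2r+2\delta$. Give the sign $+$ to singles with label 1 and doubles with label 2, and $-$ to the other remaining columns. These $N$ signs are uniform on the balanced slice. Let $b$ be the number of doubles in $R_1$.

The operator $\mathcal K$ commutes with permutations of the singles and of the doubles. Choose a maximal family of disjoint transpositions $(\alpha_i\alpha_i')$, $1\le i\le j$, of columns of like type, under all of which some mean-zero $\kappa$-eigenfunction $\phi$ is antisymmetric. By maximality, $\phi$ is symmetric in the other singles and in the other doubles. Hence
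$$\phi(R)=F(\text{number of doubles in }R)\prod_{i\le j}\big(\mathbf 1[\alpha_i\in R]-\mathbf 1[\alpha_i'\in R]\big).$$
Evaluating at a set $R$ that contains every $\alpha_i'$ and no $\alpha_i$ gives
$$(-1)^j\kappa F(t-r)=\mathbb E\big[F(b)\,\mathbf 1[\alpha_1,\dots,\alpha_j\in R_1]\bigm|R_3=R\big].\tag{A.1}$$
This is an eigenvalue equation for a nonnegative matrix, indexed by the possible numbers of doubles in such an $R$.

**Case $j\ge2$.** A row sum is at most the probability that two given signs take given values, which is at most $N/(4(N-1))$. This is at most $1/3$ for $N\ge4$, and equals $1/2$ for $N=2$. So $|\kappa|\le1/2$.

A nonzero entry in a row with $N=2$ requires $|R_1|=2$ and $R_2=\emptyset$. Then $\delta=0$, the number $m\ge4$ is even, and the entry leads to a row with $N=m-2$. If $m\ne4$, the squared matrix therefore has row sums at most $1/6$. Thus $|\kappa|\le6^{-1/2}<5/12$.

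**Case $j=1$.** Exchanging the roles of singles and doubles if necessary, let $\alpha_1$ be a single. The right side of (A.1) is half the expectation of $F(b)$ under the law proportional to
$$\binom rb\binom{r+2\delta-1}{b+\delta-1}.$$
This law is defined whenever $r\ge0$ and $r+2\delta\ge1$. It increases stochastically with $r$, because the ratio of the weights at $r+1$ and $r$ is proportional to $1/((r+1-b)(r+\delta+1-b))$. Its mean is $rN/(2(N-1))$, and the increment of the mean from $r$ to $r+1$ is
$$\frac12+\frac{N-1-2r}{2(N^2-1)}\le\frac23.$$
By monotone coupling, the expectation contracts Lipschitz constants by a factor $2/3$. So either $F$ is constant and $\kappa=-1/2$, or $|\kappa|\le1/3$.

**Case $j=0$.** We may assume $\delta\ge0$. For $0\le r\le t$, the law $P_r$ of $b$ is proportional to $\binom rb\binom{r+2\delta}{b+\delta}$. It is hypergeometric, with mean $r/2$ and variance
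$$\frac{r(r+2\delta)}{4(N-1)}=\frac{N+1}{16}+\frac{1-4\delta^2}{16(N-1)}.$$
The second difference of the variance in $r$ is negative if $\delta\ge1$. If $\delta=0$ it is at most $1/30$, the value at $r=2$. So the second difference of $P_r(b^2)$ is at most $1/2+1/30=8/15$.

Next, $r\mapsto P_r(F_0)$ is convex for every convex $F_0$, by the sign-change argument of Karlin and Novikoff (1963). Indeed, the signed measure $P_{r+1}+P_{r-1}-2P_r$ annihilates affine functions and is positive at $r+1$. On $\{0,\dots,r\}$ its density with respect to $P_r$ is
$$\frac{c'}{(r+1-b)(r+\delta+1-b)}+c''(r-b)(r+\delta-b)-2,\qquad c',c''>0,$$
which is convex in $b$. Its negative set is therefore an interval. Subtract from $F_0$ its chord over that interval, or a supporting line if the interval is a point. The difference is nonpositive on the interval and nonnegative elsewhere, so its integral is nonnegative.

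If $F$ is affine, then $\kappa=-1/2$. Otherwise scale $F$ so that its largest absolute second difference is 2. Both functions $b^2\pm F(b)$ are then convex, so the second differences of $P_r(F)=\kappa F(t-r)$ are at most $8/15$ in absolute value. Hence $|\kappa|\le4/15$. ∎

### A.3 Proof of Proposition 3

Within a block, a $p$-fiber is specified by $B$ and the column signs, and a $q$-fiber by $A$ and the row signs. An atom is the product of three sets: the admissible row signs, the admissible column signs, and the choices of diagonals.

Given the atom, the law of the column signs depends only on $B$. So $\Pi$ preserves the range of $E_p$ and, being self-adjoint, commutes with $E_p$. Given $B$, the set $A$ is independent of the column signs, which gives the formula for $E_p$. The same arguments apply to $E_q$.

Row and column signs are independent in each atom, so $(I-\Pi)E_p$ and $(I-\Pi)E_q$ have orthogonal ranges. Hence
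$$(I-\Pi)h_ph_q=(I-\Pi)(I-E_p-E_q)$$
is an orthogonal projection, and $\langle g_p,(I-\Pi)g_q\rangle\ge0$. ∎

### A.4 Proof of Proposition 4

**Part 1.** Given $A$, the set $B$ can be generated from a balanced slice with $N_2$ uncoupled signs and one couple for each table outside $A$. It consists of the couples with equal signs. This defines a law for every $A$, including those of probability zero.

Compare $A$ with $A+i$. Let the slice for $A+i$ have $\ell\le L-1$ couples and $N=N_2+2\ell$ signs. In the slice for $A$, couple $i$ has equal signs with probability $N/(2(N+1))$. If its signs differ, the other signs can be copied from the smaller slice. If they agree, the other signs can be obtained from the smaller slice by reversing one uniformly chosen sign. The expected Hamming distance between the two copies of $B$ is thus
$$\frac{N+2\ell}{2(N+1)}\le\max\Big(\frac12,\frac{2\ell}{2\ell+1}\Big)\le1-\frac1{2L}.$$
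As in path coupling (Bubley and Dyer, 1997), $\mathbb E[\,\cdot\mid A]$ contracts Hamming Lipschitz constants by this factor, and so does $\mathbb E[\,\cdot\mid B]$. Their composition has eigenvalues at most $(1-1/(2L))^2$ on mean-zero functions. This proves the claim.

**Part 2.** Let $\nu$ be uniform on the $3^L$ choices of disjoint $(A,B)$. Put
$$w_1=\frac{\omega(N_1,|A|)}{\beta(N_1)},\qquad w_2=\frac{\omega(N_2,|B|)}{\beta(N_2)},$$
both at most 1. The law in (2.3) has density $w_1w_2/z$ with respect to $\nu$, for a constant $z$.

Under $\nu(\cdot\mid A)$, each table outside $A$ contributes like two fair signs, so $\mathbb E_\nu[w_2\mid A]=\beta(N_q)/\beta(N_2)$. Wallis's integral
$$\int_0^1(1-\xi^2)^{N/2}\,d\xi=\frac1{(N+1)\beta(N)}$$
then gives
$$\frac1{\mathbb E_\nu[w_2\mid A]}=\frac{N_q+1}{N_2+1}\int t^{L-|A|}\,\pi(dt)\le2L+1.\tag{A.2}$$
Here $\pi$ is the law of $t=1-\xi^2$ when $\xi\in[0,1]$ has density proportional to $(1-\xi^2)^{N_2/2}$. The same bound holds with rows and columns exchanged. Consequently, for functions $\phi(A)$ and $\psi(B)$,
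$$\|\phi\|^2\le z^{-1}\|\phi\|_\nu^2,\qquad\|w_2\psi\|_\nu^2\le(2L+1)\,z\,\|\psi\|^2.\tag{A.3}$$

Define an operator on functions on $\{0,1\}$ by $U_t\psi(1)=\psi(0)$ and $U_t\psi(0)=t(\psi(0)+\psi(1))/2$. By (A.2),
$$\mathbb E[\psi\mid A]=\frac{N_q+1}{N_2+1}\,\Psi(A),\qquad\Psi=\int U_t^{\otimes L}(w_2\psi)\,\pi(dt).$$
Under the Bernoulli$(1/3)$ law we claim that
$$(\mathbb EU_t\psi)^2+2\operatorname{Var}(U_t\psi)\le\mathbb E\psi^2.$$
At $t=1$ the operator preserves the mean and divides the variance by 4. At $t=0$ the left side is $\frac59\psi(0)^2\le\frac23\psi(0)^2$. Convexity in $t$ gives the remaining values.

A tensor product of Hilbert space contractions is a contraction. In the Bernoulli$(1/3)$ Fourier basis we therefore have
$$\sum_I2^{|I|}\widehat\Psi(I)^2\le\|w_2\psi\|_\nu^2.$$
Discarding the terms with $|I|\ge J$ leaves a squared $\nu$-error of at most $2^{-J}\|w_2\psi\|^2_\nu$. The factor $(N_q+1)/(N_2+1)$ has degree one and is at most $2L+1$. Now apply (A.3). ∎

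### A.5 Proof of Proposition 5

Fix a $p$-fiber with $N\ge2$ signs. Let $\mu$ be uniform on the balanced slice and $\lambda$ uniform on the whole cube. Recall that $(2N)^{-1/2}\le\beta(N)\le N^{-1/2}$. In this proof, $C$ denotes absolute constants.

**Step 1: from the cube to the slice.** We show that a polynomial $\Phi$ of degree at most $r$ satisfies
$$\|\Phi\|_\mu^2\le8\sqrt{2(r+1)}\,\|\Phi\|_\lambda^2.\tag{A.4}$$
Let $X=\sum_i\sigma_i$ and $\chi=\operatorname{sgn}X$, with $\operatorname{sgn}0=0$. A superscript $i$ denotes evaluation with the $i$th sign reversed. The function $\frac12\sum_i\sigma_i(\chi-\chi^i)$ is nonnegative, and it equals $N/2$ on the slice. Changing variables gives
$$\frac N2\beta(N)\|\Phi\|_\mu^2\le\mathbb E_\lambda\big[|X|\Phi^2\big]+\frac12\sum_i\mathbb E_\lambda\big[\chi\sigma_i\big((\Phi^i)^2-\Phi^2\big)\big].$$

The Fourier coefficient of $X\Phi$ at $I$ is $\sum_{i\in I}\widehat\Phi(I-i)+\sum_{i\notin I}\widehat\Phi(I+i)$. Applying Cauchy–Schwarz to each sum gives $\|X\Phi\|_\lambda\le2\sqrt{(r+1)N}\|\Phi\|_\lambda$. So the first term on the right is at most $2\sqrt{(r+1)N}\|\Phi\|^2_\lambda$. Since $\sum_i\|(\Phi^i-\Phi)/2\|_\lambda^2\le r\|\Phi\|_\lambda^2$, the second term is at most $2\sqrt{rN}\|\Phi\|_\lambda^2$. This proves (A.4).

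**Step 2: from the slice to the cube.** We show that $\Lambda_{pq}g$ is represented by a polynomial $\phi_q$ of degree at most $2J$ in the products over $q$-couples, with
$$\|\phi_q\|_\lambda^2\le C\|\phi_q\|_\mu^2.$$
Suppose there are $\ell$ couples, so that $N_1=N-2\ell$. The law of $A$ under $\mu$ has density $\omega(N_1,|A|)/\beta(N)$ with respect to its law under $\lambda$.

First let $N_1\ge2$. The mass function of $(\sigma_1+\sigma_2)/2+\sum_{i\le a}\varepsilon_i$ is half the linear interpolation of that of $\sum_{i\le a}\varepsilon_i$. It is therefore symmetric and unimodal on $\mathbb Z$, and further convolution with $(\frac14,\frac12,\frac14)$ preserves this. So the sum that defines $\omega(N_1,a)$ has a mode at zero. Its variance is at most $2N$, and Chebyshev's inequality gives $\omega(N_1,a)\ge1/(C\sqrt N)$. The density is thus bounded below, and any representative of degree at most $J$ works.

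Now let $N_1=0$. The density is at least 1 when $|A|$ is even, and zero otherwise. If $\ell\le2J$, take the representative that vanishes when $|A|$ is odd. If $\ell>2J$, take a representative of degree at most $J$. Its square is orthogonal to $(-1)^{|A|}$, so exactly half of its squared $\lambda$-norm lies on even $|A|$.

**Step 3: multiplicity.** A nonempty set $I\subseteq\mathcal S_p$ in the Fourier support of $\phi_q$ is a union of $q$-couples, with $|I|\le4J$. Each member of $I$ then contains exactly one element of $q$, and $I$ is closed under the transposition of $q$.

This cannot hold for both $\{x,y\}$ and $\{x,z\}$ with $y\neq z$. Otherwise a member of $I$ containing $x$ would contain neither $y$ nor $z$, and its image under $(xy)$ would contain neither $x$ nor $z$. So if it holds for $j$ pairs, they are disjoint, and their transpositions generate a group of order $2^j$ acting freely on $I$. Hence $j\le\log_2(4J)$.

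**Conclusion.** Put $\Phi=\sum_q(\phi_q-\mathbb E_\lambda\phi_q)$. The three steps give
$$\|\Phi\|_\mu^2\le C\sqrt J\log(4J)\sum_q\|\phi_q\|_\mu^2.$$
Since $g$ has mean zero,
$$\sum_q\|\phi_q\|_\mu^2=\langle g,\Phi\rangle_\mu\le\|g\|_\mu\|\Phi\|_\mu.$$
Combine these inequalities and average over fibers. ∎

### A.6 Proof of Proposition 6

We first show that $H\ge1/100$ on mean-zero functions.

**Step 1: reduction to invariant functions.** The operator $H$ commutes with $\Gamma$. The transposition $\tau_p$ preserves every $p$-fiber, so $h_p\ge(I-\tau_p)/2$. By the Diaconis–Shahshahani bound in each stratum, $H\ge1$ on the orthogonal complement of the $\Gamma$-invariant functions. By Proposition 1, the kernel of $H$ consists of the constants. It thus suffices to prove
$$\|Hf\|^2\ge\frac1{100}\sum_p\|g_p\|^2\qquad\text{for every }\Gamma\text{-invariant }f.\tag{A.5}$$

Fix such an $f$. A $p$-fiber with $N_p\le2$ is a single orbit of $\tau_p$, so $g_p$ vanishes on it. Write $g_p=g_p'+g_p''$, where $g_p'$ is supported on $N_p=4$ and $g_p''$ on $N_p\ge6$.

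Put $\eta=1/(1000n^2)$, and let $J$ be the least integer with
$$2^J\ge(2M+1)^4\eta^{-3}.$$
Then $J=O(\log(nM))$.

**Step 2: two disjoint pairs.** Call an atom *minimal* if $A=B=\emptyset$, $L\ge1$ and $N_p=N_q=4$. By (2.3), its block has $(L,N_1,N_2)=(1,2,2)$ or $(2,0,0)$. Let $\mathcal T_{pq}$ be the union of the minimal atoms. We claim that
$$\langle g_p,g_q\rangle\ge\mathbb E\big[\mathbf 1_{\mathcal T_{pq}}\,\Pi g_p\,\Pi g_q\big]-\tfrac12(e_{pq}+e_{qp}),\tag{A.6}$$
where, for an absolute constant $C_2$,
$$e_{pq}=C_2\|\Lambda_{pq}g_p''\|^2+\tfrac1{1000}\|\Lambda_{pq}g_p'\|^2+6\eta\|g_p\|^2.$$
By Proposition 3 it suffices to bound $\langle\Pi g_p,\Pi g_q\rangle$ in each block. For the rest of this step, norms and probabilities are conditional on the block.

*Blocks with $L>J$.* These contain no minimal atom. Take a singular value decomposition of the conditional expectation between mean-zero functions of $A$ and of $B$. It gives orthonormal families $\phi_i(A)$ and $\psi_i(B)$ with
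$$E_p\phi_i=\rho_i\psi_i,\qquad E_q\psi_i=\rho_i\phi_i,\qquad\rho_i>0.$$
By Proposition 4, $s_i^2:=1-\rho_i^2\ge1/(2L)$.

The planes spanned by $\phi_i$ and $\psi_i$ are mutually orthogonal and invariant under $E_p$ and $E_q$. On their orthogonal complement the two projections commute, so that part of the inner product is nonnegative. In plane $i$, the ranges of $h_p$ and $h_q$ are spanned by the unit vectors $\alpha_i=h_p\phi_i/s_i$ and $h_q\psi_i/s_i$, whose inner product is $-\rho_i$. Therefore
$$\langle\Pi g_p,\Pi g_q\rangle\ge-\tfrac12\big(Q_p(g_p)+Q_q(g_q)\big),\qquad Q_p(g)=\sum_i\rho_i\langle g,\alpha_i\rangle^2,$$
with $Q_q$ defined symmetrically.

The projection $\Lambda_{pq}$ fixes functions of $B$, and it fixes polynomials of degree at most $J$ in the indicators of $A$. In particular,
$$(I-\Lambda_{pq})\alpha_i=\frac{(I-\Lambda_{pq})E_q\psi_i}{\rho_is_i}.$$
For a unit vector $\alpha$ in the span of those $\alpha_i$ with $\rho_i\ge\eta$, Proposition 4 gives
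$$\|(I-\Lambda_{pq})\alpha\|^2\le(2L+1)^3\,2^{-J}\cdot2L\eta^{-2}\le\eta.$$
Hence $\langle g,\alpha\rangle^2\le2\|\Lambda_{pq}g\|^2+2\eta\|g\|^2$ for every such $\alpha$. The indices with $\rho_i<\eta$ contribute at most $\eta\|g\|^2$ to $Q_p(g)$. Thus
$$Q_p(g_p'')\le2\|\Lambda_{pq}g_p''\|^2+3\eta\|g_p''\|^2.$$

The event $N_p=4$ forces $|B|\ge L-2$ and $|A|\le2$. By (A.2), its probability given $A$ is at most $(2L+1)(L+1)^22^{2-L}$. Since $E_pg_p'=0$, we have $\langle g_p',\alpha_i\rangle=\langle g_p',\phi_i\rangle/s_i$. Bessel's inequality and Cauchy–Schwarz give
$$Q_p(g_p')\le2L\,\|\mathbb E[g_p'\mid A]\|^2\le4(2L+1)^4\,2^{-L}\|g_p'\|^2\le\eta\|g_p'\|^2.$$
As $Q_p(g_p)\le2Q_p(g_p')+2Q_p(g_p'')$, the bound (A.6) holds in this block.

*Blocks with $L\le J$.* Here $\Lambda_{pq}$ fixes every function of $(A,B)$, so $\|\Pi g\|\le\|\Lambda_{pq}g\|$ for every $g$. Expand $\langle\Pi g_p,\Pi g_q\rangle$ into four terms. By the weighted arithmetic–geometric mean inequality, the three terms that involve $g_p''$ or $g_q''$ are covered by $e_{pq}$ and $e_{qp}$.

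It remains to consider atoms with $N_p=N_q=4$ and $\Pi g_p\,\Pi g_q\ne0$. On such an atom $|B|<L$, since otherwise $A$ is determined by $B$ and $\Pi g_p=0$. Likewise $|A|<L$. Two disjoint couples in a balanced slice of four signs have the same product. So, given this $B$, the set $A$ is empty with probability $2/3$ and equals $B^c$ with probability $1/3$. The same holds with $A$ and $B$ exchanged. The atom is therefore minimal, or else $A$ and $B$ are nonempty and complementary.

In the latter case $L\le4$. Writing bars for $\Pi$, we have
$$\bar g_p\bar g_q=\tfrac49\big(\bar f(A,B)-\bar f(\emptyset,B)\big)\big(\bar f(A,B)-\bar f(A,\emptyset)\big)\ge-\tfrac19\big(\bar f(\emptyset,B)-\bar f(A,\emptyset)\big)^2.$$
Moreover, by (2.3),
$$\bar f(\emptyset,B)-\bar f(A,\emptyset)=\bar g_q''(\emptyset,B)-\bar g_q''(\emptyset,\emptyset)+\bar g_p''(\emptyset,\emptyset)-\bar g_p''(A,\emptyset).$$
Each atom on the right is at least as likely as $(A,B)$, because $\omega(N,a)\le\omega(N,0)$. The block has at most 16 complementary atoms. Their total negative contribution is therefore at most an absolute multiple of $\|\Pi g_p''\|^2+\|\Pi g_q''\|^2$. This proves (A.6).

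A fiber with $N_p=4$ has couples for at most six pairs $q$, and $\Lambda_{pq}g_p$ vanishes on it for all other $q$. There are at most $n^2/2$ pairs in total. Proposition 5 now gives
$$\sum_qe_{pq}\le C_1C_2\sqrt J\log(4J)\,\|g_p''\|^2+\tfrac1{100}\|g_p\|^2.\tag{A.7}$$

**Step 3: minimal atoms.** Let $t_p$ be the number of triples $T\supset p$ with $m_T\ne4$. It is constant on $p$-fibers. Call $p$ *critical* at a state if $N_p=4$ and $t_p=0$ there. A minimal atom meets at most two $p$-fibers, and if it meets two then $\tau_q$ exchanges them. So the criticality of $p$ is constant on the atom, and likewise that of $q$.

On a minimal atom, set
$$\theta_{pq}=\begin{cases}7/8&\text{if only }p\text{ is critical},\\ 8/7&\text{if only }q\text{ is critical},\\ 1&\text{otherwise}.\end{cases}$$
Since $\theta_{pq}\theta_{qp}=1$,
$$\sum_{p,q}\mathbb E\big[\mathbf 1_{\mathcal T_{pq}}\Pi g_p\,\Pi g_q\big]\ge-\sum_{p,q}\mathbb E\big[\mathbf 1_{\mathcal T_{pq}}\theta_{pq}(\Pi g_p)^2\big].$$
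We bound the loss on the right one $p$-fiber at a time. By Jensen's inequality, we may replace $\Pi g_p$ by the average of $g_p$ over the intersection of the atom with the fiber.

Fix a $p$-fiber $\mathcal F$ with $N_p=4$. Up to $\tau_p$, its states are the three *splits* of the four coordinates into two halves of equal sign. So $g_p$ takes values $\gamma_1,\gamma_2,\gamma_3$ with sum zero, and its mean square is $\gamma^2=\frac13\sum_j\gamma_j^2$.

A pair $q$ that has a couple *belongs* to the split $j(q)$ in which its couples have equal signs. At most two pairs belong to each split. If $\mathcal F$ meets $\mathcal T_{pq}$, the intersection consists of the other two splits. The loss due to $q$ on $\mathcal F$ is then at most
$$\theta_{pq}\cdot\tfrac23\big(\gamma_{j(q)}/2\big)^2=\theta_{pq}\,\gamma_{j(q)}^2/6.$$
Without the weights $\theta_{pq}$, these losses sum to at most $\gamma^2$. If $p$ is not critical, the total loss is therefore at most $\frac87\gamma^2$.

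Now let $p$ be critical. Call $q$ *hard* if $\mathcal F$ meets $\mathcal T_{pq}$ and $q$ is critical there. We claim that
$$\sum_{q\text{ hard}}\gamma_{j(q)}^2/6\le\tfrac56\gamma^2.\tag{A.8}$$
If at most one split has two hard pairs, this follows from $\sum_j\gamma_j^2=3\gamma^2$ and $\gamma_j^2\le2\gamma^2$.

Otherwise, say that split 1 has hard pairs $q_1\ne q_1'$ and split 2 has hard pairs $q_2\ne q_2'$. Both $q_1\triangle q_1'$ and $q_2\triangle q_2'$ equal the symmetric difference of all four members of $\mathcal S_p$, and this set is nonempty. So there are hard pairs $\{x,z\}$ and $\{y,z\}$ belonging to splits 1 and 2 respectively.

Take $G\in\mathcal F$ in split 3. At $G$ we have $N_{\{x,z\}}=N_{\{y,z\}}=m_{\{x,y,z\}}=4$, so $N_{\{x,y\}}=0$ by (2.1). Thus $(xy)$ fixes $G$ and permutes $\mathcal S_p$. It sends $\{x,z\}$-couples to $\{y,z\}$-couples, so it exchanges splits 1 and 2. Invariance of $f$ gives $\gamma_1=\gamma_2=-\gamma_3/2$.

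The transposition $(xy)$ moves some member of $\mathcal S_p$ and preserves the signs at $G$. Hence $\{x,y\}$ belongs to split 3. It is not hard, for the following reason. Its block has $N_2=0$, so a minimal atom meeting $\mathcal F$ would require two $\{x,y\}$-couples. Then $(xy)$ would act on $\mathcal S_p$ as a double transposition, which fixes every split.

So split 3 has at most one hard pair. The sum in (A.8) is then at most $(4\gamma_1^2+\gamma_3^2)/6=\frac23\gamma^2$, which proves the claim. The total loss on a critical fiber is consequently at most
$$\big(\tfrac78+\tfrac18\cdot\tfrac56\big)\gamma^2=\tfrac{47}{48}\gamma^2.$$

**Step 4: summation.** By Proposition 2, the sum over triples in (2.2) is at least $\frac16\sum_p\mathbb E[t_pg_p^2]$. Together with (A.6), (A.7) and Step 3, this gives
$$\|Hf\|^2\ge\sum_p\mathbb E\big[(b_p-\tfrac1{100})\,g_p^2\big],$$
where for $p\subseteq V_a$
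$$b_p=\begin{cases}1+\frac{|V_a|-2}6-C_1C_2\sqrt J\log(4J)&\text{if }N_p\ge6,\\[2pt] \frac76-\frac87&\text{if }N_p=4\text{ and }p\text{ is not critical},\\[2pt] 1-\frac{47}{48}&\text{if }p\text{ is critical}.\end{cases}$$
In the first case we used that $t_p=|V_a|-2$, by (2.1). Since $\sqrt J\log(4J)=O((\log(nM))^{2/3})$, condition (2.4) with $C_0$ large ensures $b_p\ge1/48$ in every case. This proves (A.5).

**Step 5: comparison with switches.** Let $\mathcal L_p$ act on each $p$-fiber as the sum of $I-\tau$ over all transpositions of its $N_p$ coordinates. The Diaconis–Shahshahani bound gives $\mathcal L_p\ge2h_p$. Each switch at $p$ is performed with probability $D^{-2}$, so the transition matrix $P$ satisfies
$$I-P=D^{-2}\sum_p\mathcal L_p\ge2D^{-2}H.$$
The spectral gap is therefore at least $1/(50D^2)$. A lazy symmetric chain with gap $\lambda_*$ is within $\epsilon$ of uniform after $\lceil\lambda_*^{-1}\log(|\Omega|/\epsilon)\rceil$ steps (Levin and Peres, 2017, Chapter 12). Finally, $|\Omega|\le n^D$. ∎

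**Remark.** In the proof of the gap, $n$ and $M$ enter only through two bounds: there are at most $n^2/2$ pairs, and every block has $L\le M$.

### A.7 Proof of Proposition 7

Fix a stratum with $n_a=|V_a|\ge2$. A *round* modifies the instance as follows. First add a singleton stratum $\{z\}$, with $n_a$ groups of the form $\{z,v\}$, $v\in V_a$. This raises $d_a$ by one and leaves the number of states unchanged. Then, for $r=n_a,\dots,2$, reduce the number of groups at $z$ from $r$ to $r-1$, and add a new singleton stratum $\{z'\}$ with one group of the form $\{z',v\}$, $v\in V_a$.

Let $\Omega^-$ and $\Omega^+$ be the state spaces before and after one such reduction. Call a state of $\Omega^+$ *good* if the contact of $z'$ is not a contact of $z$. Merging $z'$ into $z$ shows that there are exactly $r|\Omega^-|$ good states.

In a state that is not good, let $u$ be the common contact, and choose $v\in V_a$ that is not a contact of $z$. The coordinate $\{z'\}$ of the $\{u,v\}$-fiber has sign $+1$, so some coordinate has sign $-1$. Exchanging the two signs is a switch to a good state. Each state has at most $D_+^2$ neighbors, where $D_+$ is the number of incidences. So at least a fraction $1/(1+D_+^2)$ of the states are good.

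Perform $s=\lceil8nM^2/\epsilon\rceil$ rounds in each such stratum, where $0<\epsilon<1$. The final instance has
$$\sum_{G\in\mathcal X}\ \prod_{a:\,n_a\ge2}\frac{(sn_a)!}{\prod_{v\in V_a}(s+\Delta_v)!}$$
states, where $\Delta_v=d_a-d_G(v)$ refers to the original instance. We have $|\Delta_v|\le M$, and the $\Delta_v$ sum to zero in each stratum. Also
$$\Big|\log\frac{(s+\Delta_v)!}{s!\,s^{\Delta_v}}\Big|\le\frac{2M^2}s.$$
The final count is therefore within a factor $e^{\pm\epsilon/4}$ of the explicit number
$$\prod_c\binom{\prod_a\binom{n_a}{c_a}}{Z_c}\ \prod_{a:\,n_a\ge2}\frac{(sn_a)!}{(s!)^{n_a}}.$$

The added individuals create no pairs. Each added group has only one member in a non-singleton stratum, so it lies in no table. By the remark above, the gap bound of Proposition 6 holds for every intermediate instance. A starting state is found in polynomial time by listing distinct groups of the required compositions and applying descents.

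There are at most $sn$ fractions of good states to estimate. Each is bounded below by an inverse polynomial, and each can be estimated by running the switch chain. The standard product estimator (Jerrum, Valiant and Vazirani, 1986) recovers their product within a factor $e^{\pm\epsilon/4}$, with probability at least $3/4$, in polynomial time. Multiplying by the explicit number above and dividing by the known factors $r$ gives the required estimate of $|\Omega|$. ∎
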